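\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\sL}{\mathsf L}
\newcommand{\ep}{\epsilon}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\bff}{\mathbf f}
\newcommand{\bfe}{\mathbf e}
\newcommand{\bfh}{\mathbf h}
\newcommand{\bfc}{\mathbf c}
\newcommand{\bfk}{\mathbf k}
\renewcommand{\Re}{\operatorname{Re}}
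\renewcommand{\Im}{\operatorname{Im}}

\title{Stable and generic blow-up for the (CR) equation\\ in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The continuous resonant (CR) equation is the weakly nonlinear, large box limit of the cubic Schr\"odinger equation. It is known to be globally well-posed in dimensions $2$, $3$ and $4$. We prove that, in all sufficiently high dimensions, it has Schwartz solutions which blow up in finite time, through a cascade that reaches infinite frequency. The singularity is asymptotically self-similar, with a complex anomalous exponent, and it is stable under radial perturbations. Blow-up is moreover generic among radial solutions: in every weighted $L^2$ space at or above the critical one, the radial data of global solutions are nowhere dense.
\end{abstract}

\section{Introduction}

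\subsection{Presentation of the equation}

We study the continuous resonant equation
\begin{equation}\tag{CR}\label{CR}
i\partial_t g=\cT(g,g,g),\qquad (t,\xi)\in\RR\times\RR^d,
\end{equation}
where
$$
\cT(g_1,g_2,g_3)(\xi)=\iint_{(\RR^d)^2} g_1(\xi+q)\,\overline{g_2(\xi+p+q)}\,g_3(\xi+p)\,\delta(2p\cdot q)\,dp\,dq .
$$
The arguments $\xi_1,\xi_2,\xi_3$ of the three functions form a rectangle with $\xi$, so that $|\xi_1|^2+|\xi_3|^2=|\xi_2|^2+|\xi|^2$.

The equation was derived by Faou, Germain and Hani~\cite{FGH} for $d=2$, and by Buckmaster, Germain, Hani and Shatah~\cite{BGHS1} in higher dimensions. It governs the Fourier coefficients of small solutions of the cubic nonlinear Schr\"odinger equation (NLS) on a large torus. Growth of the weighted norms of $g$ therefore corresponds to growth of Sobolev norms for NLS, and a main reason to study~\eqref{CR} is to find out whether, and how fast, resonant interactions produce a cascade.

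The Cauchy problem was treated in~\cite{BGHS}. It is locally well-posed in the critical space
$$
X=\dot L^{2,\frac{d-2}2}
$$
and in $L^{2,s}$ for $s\ge\frac{d-2}2$. For $d\le4$, conservation of mass and kinetic energy makes solutions in $L^{2,1}$ global. For $d\ge5$ all the known conservation laws are supercritical. As far as we know, neither global existence nor blow-up has been proved in any of these dimensions.

The cascades constructed for NLS and its discrete resonant system in~\cite{CKSTT,Hani,HPTV}, and the recent unbounded orbits of Chen~\cite{Chen} on $\mathbb T^2$, belong to globally well-posed problems. Finite time singularities of resonant systems were observed numerically for the anti-de Sitter problem by Bizo\'n, Maliborski and Rostworowski~\cite{BMR}, and exhibited in solvable models by Biasi and G\'erard~\cite{BG}. The energy supercritical defocusing NLS can itself blow up~\cite{MRRS,BCGS}, but these are large solutions, which the weakly nonlinear limit does not describe.

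\subsection{Main results}

There exists $d_0$ such that the three theorems below hold for every $d\ge d_0$.

\begin{theorem}[A self-similar solution]\label{thm1}
There exist $A>0$, $\gamma\in\CC$ and a continuous function $F$ on $[0,\infty)$, with $F(0)=1$ and $|F(z)|\lesssim e^{-2z/3}$, such that
$$
g_*(t,\xi)=A\,|\xi|^{2-d+2\gamma}\,F\big((1-t)^{\frac1{1+\kappa}}|\xi|^2\big),\qquad \kappa=2\Re\gamma,
$$
solves~\eqref{CR} in $X$ for $t<1$. Its norm in $X$ is a positive multiple of $(1-t)^{-1/2}$. As $d\to\infty$,
$$
F\to e^{-z}\ \text{uniformly},\qquad \Re\gamma\sim\sqrt{\frac{\pi}{8d}},\qquad \Im\gamma\sim\frac{\pi}{\log d}.
$$
\end{theorem}

Write $Q=g_*(0)$, and let $\cG$ be the group of the symmetries
$$
Gg(\xi)=\mu\,e^{i\tau|\xi|^2}g(\lambda\xi),\qquad \mu\in\CC\setminus\{0\},\quad\tau\in\RR,\quad\lambda>0 .
$$
The solution $g_G$ with datum $GQ$ is a transform of $g_*$, and blows up at a finite time $T_G$. Let $\cB$ be the set of radial $g_0\in X$ for which there are $G\in\cG$ and $\delta>0$ such that the solution $g$ with datum $g_0$ exists on $[0,T_G)$ and satisfies
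$$
\|g(t)-g_G(t)\|_X\lesssim (T_G-t)^{-\frac12+\delta}.
$$
Thus $\cB$ consists of the radial data which blow up like $g_*$.

\begin{theorem}[Blow-up from smooth data]\label{thm2}
The set $\cB$ contains functions in $C_c^\infty(\RR^d)$. The corresponding solutions remain in the Schwartz class up to their finite blow-up time $T$, and
$$
\big\||\xi|^sg(t)\big\|_{L^2}\gtrsim (T-t)^{-\frac{s-s_*}{2(1+\kappa)}}\qquad\text{for every } s>s_*=\frac d2-2-\kappa .
$$
\end{theorem}

\begin{theorem}[Stability and genericity]\label{thm3}\leavevmode
\begin{itemize}
\item[(i)] The set $\cB$ is open in $X_\rad$.
\item[(ii)] Let $s\ge\frac{d-2}2$. Every $g_0\in L^{2,s}_\rad$ whose solution exists for all $t\ge0$ is a limit in $L^{2,s}$ of elements of $\cB$.
\end{itemize}
Consequently, an open and dense set of data in $L^{2,s}_\rad$ gives solutions which blow up in finite time in both time directions.
\end{theorem}

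\begin{remark}
Consider NLS on the torus of side $N$ with coupling constant $\varepsilon^2=N^{-2}$, normalized as in~\cite{BGHS1}, and set $T_R=\frac{\zeta(d)}{\zeta(d-1)}N^2\varepsilon^{-2}$. Let $g$ be a Schwartz solution of~\eqref{CR} on $[0,M]$. By~\cite[Theorem 1]{BGHS1}, the solution with Fourier coefficients $\widehat u_K(0)=\overline{g(0,K)}$ satisfies $|\widehat u_K(tT_R)|-|g(t,K)|\to0$ as $N\to\infty$, uniformly in $K$ and $t\le M$. For the data of Theorem~\ref{thm2} and $s>s_*$, the $H^s$ norm of $u$ is therefore multiplied by any prescribed factor before the time $T\,T_R$, once $N$ is large. Here $T$ does not depend on the factor.
\end{remark}

\begin{remark}
We do not compute $d_0$, and the dimensions $5\le d<d_0$ remain open. Stability is proved only under radial perturbations. We make no claim of blow-up for NLS itself.
\end{remark}

\subsection{The mechanism}

The following discussion is heuristic. Write $g=|\xi|^{2-d}m(|\xi|^2)$ and $z=|\xi|^2$. In high dimensions two random directions are almost orthogonal. The dominant rectangles then have $\xi_1$ almost orthogonal to $\xi_3$, and $|\xi_2|^2$ of size $\ep z$, with $\ep\approx d^{-1/2}$. Up to a constant, the equation resembles
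$$
i\partial_tm(z)=\overline{m(\ep z)}\int_0^zm(y)\,m(z-y)\,dy .
$$
Suppose that $m$ carries a slowly turning phase $z^{i\omega}$. The separation between the scales $z$ and $\ep z$ produces the factor $e^{i\omega\log(1/\ep)}$, which cancels the $i$ on the left when $\omega\log(1/\ep)=\pi/2$. What remains is $\partial_tm=m*m$, which has the singular solution $e^{-(1-t)z}$.

The limit is degenerate, since nearby values of $\omega\log(1/\ep)$ work equally well. The angle $\pi/2$ is selected at order $\ep$, and the same correction makes the solution stable, with a slow eigenvalue of order $-\ep$.

Section~\ref{sec2} gives an exact version of the radial equation above, and Section~\ref{sec3} constructs the profile. Section~\ref{sec4} passes to smooth data by a finite-dimensional correction, a standard strategy (see for instance~\cite{MRRS,BCGS}). The spectrum is analyzed in Section~\ref{sec5}, which is needed only for Theorem~\ref{thm3}. In Section~\ref{sec6} we remove the symmetry modes by Brouwer's theorem, as in~\cite{DS}. The density argument there is in the spirit of Hani's long-time strong instability~\cite{Hani}.

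\subsection{Notations}

We write $\|g\|_{\dot L^{2,s}}=\||\xi|^sg\|_{L^2}$ and $\|g\|_{L^{2,s}}=\|\langle\xi\rangle^sg\|_{L^2}$. The subscript $\rad$ denotes radial functions. On $(0,\infty)$, $f*h(z)=\int_0^zf(y)h(z-y)\,dy$. We set
$$
\ep=(d-2)^{-1/2},\qquad \sL=\log\frac1\ep,\qquad \beta=\frac{\sqrt{2\pi}}8 .
$$
Implicit constants may depend on $d$ in Sections~\ref{sec21}, \ref{sec4} and~\ref{sec6}. Elsewhere they do not, unless we say so, and $o(1)$ refers to $d\to\infty$.

\section{Structure of the equation}\label{sec2}

\subsection{Boundedness and compactness}\label{sec21}

A change of variables shows that, for $G\in\cG$,
\begin{equation}\label{sym}
\cT(Gg_1,Gg_2,Gg_3)=|\mu|^2\lambda^{2-2d}\,G\,\cT(g_1,g_2,g_3).
\end{equation}
So $\cG$ maps solutions to solutions, after a linear rescaling of time. It acts strongly continuously on $X$. The boundedness of $\cT$ on $X$ is from~\cite{BGHS}; we need two complements.

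\begin{proposition}\label{prop1}
Let $d\ge3$.
\begin{itemize}
\item[(i)] $\cT$ is bounded from $X^3$ to $X$, and $\|\cT(g,g,g)\|_{\dot L^{2,s}}\lesssim\|g\|_X^2\|g\|_{\dot L^{2,s}}$ for all $s\ge0$.
\item[(ii)] If $f,g\in X$ and $h_n\rightharpoonup0$ in $X$, then $\cT(h_n,f,g)=\cT(g,f,h_n)$ and $\cT(f,h_n,g)$ tend to $0$ in $X$.
\end{itemize}
\end{proposition}

\begin{proof}
Write $u_g=e^{i\tau\Delta}\check g$, with $\check g$ the inverse Fourier transform. Up to a constant, $\cT(g_1,g_2,g_3)$ is the Fourier transform of $\int e^{-i\tau\Delta}(u_{g_1}\overline{u_{g_2}}u_{g_3})\,d\tau$, see~\cite[Proposition 1]{BGHS}. The Strichartz estimates $\|u_g\|_{L^{2(d+2)/d}_{\tau,x}}\lesssim\|g\|_{L^2}$ and $\|u_g\|_{L^{d+2}_{\tau,x}}\lesssim\|g\|_X$, with the dual of the first, give
$$
\|\cT(g_1,g_2,g_3)\|_{L^2}\lesssim\|g_1\|_{L^2}\|g_2\|_X\|g_3\|_X .
$$
The kernel of $\cT$ is positive, and $|\xi|^s\lesssim|\xi_1|^s+|\xi_3|^s$ on its support. This proves (i).

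For (ii) we may take $f,g\in C_c^\infty$. Suppose first that $h_n$ is supported in $|\xi|\le K$. Then $u_{h_n}\to0$ pointwise and boundedly, since $|\xi|^{2-d}$ is locally integrable. As $|u_fu_g|\in L^1_\tau L^2_x$, both expressions tend to zero in $L^2$. They are supported in a fixed ball, so they tend to zero in $X$.

Suppose next that $h$ is supported in $|\xi|>K$, with $K$ large. Then $\cT(f,h,g)=0$. In $\cT(h,f,g)$ we have $|\xi|\sim|\xi_1|$, and the constraint is $\delta(2(\xi-\xi_3)\cdot(\xi_2-\xi_3))=\delta(2(\xi_1-\xi_2)\cdot(\xi_3-\xi_2))$. Integrating it in $\xi_2$ at fixed $\xi$, or in $\xi_3$ at fixed $\xi_1$, gives $O(1/K)$. By Schur's test, $\|\cT(h,f,g)\|_X\lesssim K^{-1}\|h\|_X$. The two cases together prove (ii).
\end{proof}

Thus~\eqref{CR} is an ODE in $X$. By (i) and Gronwall's lemma, a solution with datum in $L^{2,s}$, $s\ge\frac{d-2}2$, stays in this space as long as it exists in $X$. The same is true of the Schwartz class: $\partial_\xi$ acts on $\cT$ by the Leibniz rule, so the derivatives of each order satisfy linear equations with sources controlled by lower orders.

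\subsection{The equation for radial functions}

\begin{proposition}\label{prop2}
For $d$ large, there are $C_d>0$ and positive random variables $r_1,r_2,r_3$ such that, for $g_j=|\xi|^{2-d}m_j(|\xi|^2)\in X$ and $z=|\xi|^2$,
\begin{equation}\label{radial}
\cT(g_1,g_2,g_3)=C_d\,|\xi|^{2-d}\,z\;\EE\big[m_1(zr_1)\overline{m_2(zr_2)}m_3(zr_3)\big].
\end{equation}
With $\eta=r_2/\ep$, they have the following properties.
\begin{itemize}
\item[(i)] $r_1+r_3=1+r_2$, and the law is invariant under the exchange of $r_1$ and $r_3$.
\item[(ii)] $\EE[r_1^{p_1}\eta^{p_2}r_3^{p_3}]\lesssim1$ for $-\frac15\le p_j\le10$.
\item[(iii)] The law of $(r_1,\eta)$ converges in total variation to that of $(u,|x|\sqrt{u(1-u)})$, where $u$ is uniform on $(0,1)$ and $x$ is an independent standard Gaussian.
\end{itemize}
\end{proposition}

We denote by $\EE_\infty$ the expectation for the limit law. Under it $\eta$ has a density, and $\EE_\infty\eta=\frac\pi8\sqrt{2/\pi}=\beta$.

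\begin{proof}
By scaling, take $|\xi|=1$. Let $r_j=|\xi_j|^2$, distributed according to the normalization of the measure $(r_1r_2r_3)^{-n/2}\delta(2p\cdot q)\,dp\,dq$, where $n=d-2$. Once this measure is known to be finite, \eqref{radial} and (i) are clear.

Write $p=(a-b)\mathbf n$, where $a\in\RR$, $|\mathbf n|=1$ and $b=\xi\cdot\mathbf n\in(0,1)$. Then $q\perp\mathbf n$. Let $h$ be the length of the component of $\xi_1$ orthogonal to $\mathbf n$. We have
$$
r_1=b^2+h^2,\qquad r_2=a^2+h^2,\qquad r_3=a^2+1-b^2,
$$
and $\delta(2p\cdot q)\,dp\,dq$ becomes a multiple of $|a-b|^n(1-b^2)^{(n-1)/2}h^n\,da\,db\,dh$. Introduce $x,y\in\RR$ by
$$
a=\ep x\sqrt{1-b^2},\qquad h-\frac{|ab|}h=\ep y\,|a-b| .
$$
Since $r_1r_2=(ab+h^2)^2+h^2(a-b)^2$, the measure becomes a multiple of $\pi_d\,db\,dx\,dy$ on $(0,1)\times\RR^2$, with
$$
\pi_d=\frac{|a-b|\,h^2}{h^2+|ab|}\Big(1+\frac{x^2}n\Big)^{-n/2}\Big(1+\frac{y^2}n+\frac{4(ab)_+}{(a-b)^2}\Big)^{-n/2}.
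$$
Let $\varrho=2+|x|+|y|$. For every $P$ we have $\pi_d\lesssim_P\varrho^{-P}$ when $d$ is large. For fixed $(b,x,y)$ with $x\ne0$, we have $h^2/\ep\to|x|b\sqrt{1-b^2}$, and hence
$$
\pi_d\to\tfrac12\,b\,e^{-(x^2+y^2)/2}\,\mathbf 1_{x<0}.
$$
This convergence holds in $L^1$ by domination.

The equation for $h$ gives $h\le\sqrt\ep\,\varrho^2$, and then $|ab|/h\le2\sqrt\ep\,\varrho^2$. Therefore
$$
b^2\le r_1\lesssim\varrho^4,\qquad 1-b^2\le r_3\lesssim\varrho^2,\qquad \frac{x^2b^2(1-b^2)}{4\varrho^4}\le\eta\lesssim\varrho^4 .
$$
These bounds prove (ii).

On $\{x<0\}$, the map $(b,x,y)\mapsto(r_1,\eta,y)$ converges in $C^1_{\rm loc}$ to the diffeomorphism $(b,x,y)\mapsto(b^2,|x|b\sqrt{1-b^2},y)$. On a compact box in this region it is thus a diffeomorphism for large $d$, and the image densities converge in $L^1$. Such boxes carry an arbitrarily large proportion of the mass, which proves (iii).
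\end{proof}

For small $\gamma\in\CC$ with $\Re\gamma\ge0$, define
$$
\Lambda(\gamma)=\EE\big[(r_1r_3)^\gamma\eta^{\bar\gamma}\big],\qquad
\EE_\gamma[\Xi]=\Lambda(\gamma)^{-1}\,\EE\big[(r_1r_3)^\gamma\eta^{\bar\gamma}\,\Xi\big].
$$
By (ii), $\EE|(r_1r_3)^\gamma\eta^{\bar\gamma}-1|=O(|\gamma|)$. So if $\gamma\to0$ as $d\to\infty$, then $\Lambda(\gamma)\to1$, and the complex measure $\EE_\gamma$ satisfies (i) and (iii). Its total variation measure, which we denote by $\EE^*$, satisfies (ii) for $-\frac15\le p_j\le9$. We set
$$
\cN(f_1,f_2,f_3)(z)=\EE_\gamma\big[f_1(zr_1)\overline{f_2(zr_2)}f_3(zr_3)\big].
$$

\subsection{Self-similar variables}

Given $\gamma$, let $\kappa=2\Re\gamma$, and define
$$
S(\sigma)g(\xi)=e^{(\frac d2-1-\gamma)\sigma}g(e^{\sigma/2}\xi),\qquad 1-t=e^{-(1+\kappa)\sigma},\qquad\Phi(\sigma)=S(\sigma)g(t).
$$
The group $S(\sigma)$ lies in $\cG$, and
\begin{equation}\label{norms}
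\|S(\sigma)g\|_{\dot L^{2,s}}=e^{-(s-s_*)\sigma/2}\|g\|_{\dot L^{2,s}},\qquad\text{so that}\quad\|S(\sigma)g\|_X=(1-t)^{1/2}\|g\|_X .
\end{equation}
Let $\mathcal A$ be its generator. By~\eqref{sym}, \eqref{CR} is equivalent to
\begin{equation}\label{ss}
\partial_\sigma\Phi=\mathcal A\Phi-i(1+\kappa)\cT(\Phi,\Phi,\Phi),
\end{equation}
understood in Duhamel form. The substitution $\Phi=A|\xi|^{2-d+2\gamma}f(|\xi|^2)$ identifies $X_\rad$ with $L^2(z^\kappa dz)$, and $S(\sigma)$ with $f\mapsto f(e^\sigma\cdot)$. By~\eqref{radial}, equation~\eqref{ss} becomes
\begin{equation}\label{ssrad}
\partial_\sigma f=zf'+v\,z^{1+\kappa}\cN(f,f,f),\qquad v=-i(1+\kappa)A^2C_d\,\ep^{\bar\gamma}\Lambda(\gamma).
\end{equation}
We always choose $A>0$ so that $|v|=1$. To prove Theorem~\ref{thm1}, we must find $\gamma$, $F$ and $v=e^{i\theta}$ with
\begin{equation}\label{profile}
F'+v\,z^{\kappa}\cN(F,F,F)=0,\qquad \kappa=2\Re\gamma,\qquad \theta=\sL\Im\gamma-\frac\pi2+\arg\Lambda(\gamma).
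\end{equation}

\section{The self-similar solution}\label{sec3}

Throughout this section $v=e^{i\theta}$ with $|\theta|\le\frac\pi4$, and $F_v=e^{-vz}$. Note that $\Re v\ge 2^{-1/2}>\frac23$.

\subsection{Function spaces}

For $\alpha\in\{\frac12,\frac23\}$, let $w_\alpha=(1+z)^{-1/2}e^{-\alpha z}$. Let $Y_\alpha$ be the space of continuous functions on $(0,\infty)$ with finite norm
$$
\|\phi\|_{Y_\alpha}=\sup_{z>0}z^{1/2}e^{\alpha z}|\phi(z)| .
$$
Let $Z_\alpha$ be the space of the functions $H=-\int_z^\infty\phi$ with $\phi\in Y_\alpha$, normed by $\|H'\|_{Y_\alpha}$. Let $Z_\alpha^0$ be the subspace where $H(0)=0$. On the unit ball of $Z_\alpha$,
$$
|H|\lesssim w_\alpha,\qquad |H(z)-H(0)|\le2\sqrt z,\qquad |zH'|\lesssim1 .
$$
We call a family of functions \emph{tight} if they are all bounded by the same multiple of
$$
z^{-1/2}e^{-\alpha z}\min(z,1/z)^{1/32}.
$$
On a tight family, locally uniform convergence on $(0,\infty)$ implies convergence in $Y_\alpha$. A tight and locally equicontinuous family is precompact in $Y_\alpha$.

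Since $r_1+r_3\ge1$, one of $r_1,r_3$ is at least $\frac12$, and so
\begin{equation}\label{product}
w_\alpha(zr_1)w_\alpha(zr_2)w_\alpha(zr_3)\lesssim w_\alpha(z)(1+z)^{-1/16}\big(1+r_1^{-1/16}+r_3^{-1/16}\big).
\end{equation}
Hence $\cN(f_1,f_2,f_3)$ is tight if $|f_j|\lesssim w_\alpha$. It remains tight after multiplication by $(1+|\log z|)\max(z,1/z)^{1/100}$. If the $f_j$ are bounded in $Z_\alpha$, it is also locally equicontinuous, because $|zf_j'|\lesssim1$. The same statements hold for $z^{-1}f_1*f_3=\int_0^1f_1(zu)f_3(z(1-u))\,du$.

\begin{lemma}\label{lemlimit}
Suppose that $\gamma\to0$ and $\sup|F-F_v|\to0$ as $d\to\infty$, and that $f,F$ are continuous with $|f|+|F|\lesssim w_\alpha$. Then, in $Y_\alpha$ and uniformly in $f$ and $\theta$,
$$
\cN(f,F,F)=z^{-1}F_v*f+o(1),\qquad \cN(F,f,F)=F_v\;\EE_\infty\overline{f(\ep z\eta)}+o(1).
$$
\end{lemma}

\begin{proof}
All the terms are tight, so we may restrict $z$ to a compact set. The integrands are bounded functions of $(r_1,\eta)$. By Proposition~\ref{prop2}(iii), we may replace $\EE_\gamma$ by $\EE_\infty$, with $(r_1,r_2,r_3)=(u,\ep\eta,1-u+\ep\eta)$. It remains to replace $F$ by $F_v$ and to let $\ep\to0$ in the arguments of $F_v$.
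\end{proof}

\subsection{The limiting linear problem}

Define
$$
\cD_vH=H'+\frac{2v}z\,F_v*H,\qquad \ell_v(\phi)=\int_0^\infty(vz^2-2z)\,\phi(z)\,dz .
$$
An integration by parts shows that $\ell_v(H')=-\int(2vz-2)H$, and Fubini's theorem shows that $\ell_v(2vz^{-1}F_v*H)=\int(2vz-2)H$. Together with two Gamma integrals, this gives
\begin{equation}\label{ell}
\ell_v(\cD_vH)=0,\qquad \ell_v(zF_v)=2v^{-3},\qquad \ell_v(F_v\log z)=v^{-2}.
\end{equation}

\begin{lemma}\label{lemlinear}
The map $(H,k)\mapsto\cD_vH+kvF_v\log z$ is an isomorphism from $Z_\alpha^0\times\CC$ onto $Y_\alpha$, which depends continuously on $\theta$ in norm. The preimage of $\phi$ has $k=v\,\ell_v(\phi)$.
\end{lemma}

\begin{proof}
The map $(H,k)\mapsto H'$ has a one-dimensional kernel, and its range is the hyperplane $\{\int\phi=0\}$. The remaining terms are compact, so our map is Fredholm of index zero. The formula for $k$ follows from~\eqref{ell}. An element of the kernel thus has $k=0$ and $|H'(z)|\le2\sup_{[0,z]}|H|$. As $H(0)=0$, Gronwall's lemma gives $H=0$. Continuity in $\theta$ follows from $|\partial_vF_v|\lesssim w_\alpha$.
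\end{proof}

\subsection{Construction of the profile}

The following proposition implies Theorem~\ref{thm1}. Indeed $F$ and $zF'$ belong to $L^2(z^\kappa dz)$, so $Q=A|\xi|^{2-d+2\gamma}F(|\xi|^2)$ is an equilibrium of~\eqref{ss}, and $g_*(t)=S(-\sigma)Q$.

\begin{proposition}\label{prop3}
For $d$ large, \eqref{profile} has a solution $F=F_v+\ep H$, with $H\in Z^0_{2/3}$, such that
$$
\theta\to0,\qquad \kappa/\ep\to4\beta,\qquad \sL\Im\gamma\to\frac\pi2,\qquad H\to H_\infty\ \text{ in }Z_{2/3},
$$
where
\begin{equation}\label{Hinf}
\cD_1H_\infty=2\beta ze^{-z}-4\beta e^{-z}\log z .
\end{equation}
\end{proposition}

\begin{proof}
We take $\alpha=\frac23$. At first we treat $\kappa=\ep k$ as a complex unknown, independent of $\gamma$ and $\theta$. Let $\mathcal C$ be the closed convex set of the $(H,k,\rho,\varpi,\theta)$ with
$$
H\in Z_\alpha^0,\qquad\|H\|_{Z_\alpha}+|k|\le R,\qquad 0\le\rho\le1,\qquad0\le\varpi\le\pi,\qquad|\theta|\le\tfrac\pi4,
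$$
where $R$ is a large constant. To such a point we associate $\gamma=\ep\rho+i\varpi/\sL$ and $F=F_v+\ep H$.

\underline{Step 1: expansion of the equation.}
By Proposition~\ref{prop2}(i),
$$
\cN(F_v,F_v,F_v)=F_v\,\EE_\gamma\big[e^{-2\ep z\eta\cos\theta}\big].
$$
Therefore $\ep^{-1}\big(z^{\ep k}\cN(F,F,F)-F_v\big)$ equals
$$
\frac{z^{\ep k}-1}\ep\,\cN(F,F,F)+F_v\,\EE_\gamma\frac{e^{-2\ep z\eta\cos\theta}-1}\ep+2\cN(H,F_v,F_v)+\cN(F_v,H,F_v),
$$
plus terms of higher degree in $H$, which are $O(\ep)$ in $Y_\alpha$. The four terms displayed are tight. Up to errors which are $o(1)$ in $Y_\alpha$, uniformly on $\mathcal C$, they equal respectively
$$
kF_v\log z,\qquad-2\beta\cos\theta\,zF_v,\qquad 2z^{-1}F_v*H,\qquad0 .
$$
For the second we used $\EE_\gamma\eta\to\beta$ and $\EE^*\eta^2\lesssim1$. For the last two we used Lemma~\ref{lemlimit} and $|H(\ep z\eta)|\lesssim\sqrt{\ep z\eta}$. Thus the equation $F'+vz^{\ep k}\cN(F,F,F)=0$ reads
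\begin{equation}\label{fixed}
\cD_vH+kvF_v\log z=2\beta v\cos\theta\,zF_v+\mathcal E,\qquad \sup_{\mathcal C}\|\mathcal E\|_{Y_\alpha}=o(1).
\end{equation}
For fixed $d$, the values of $\mathcal E$ on $\mathcal C$ are tight and locally equicontinuous. By dominated convergence, $\mathcal E$ is then a continuous map from $\mathcal C$ into a compact subset of $Y_\alpha$.

\underline{Step 2: the fixed point.}
Let $(H^+,k^+)$ be the preimage of the right-hand side of~\eqref{fixed} given by Lemma~\ref{lemlinear}. By~\eqref{ell},
\begin{equation}\label{kplus}
k^+=4\beta\,e^{-i\theta}\cos\theta+o(1).
\end{equation}
Consider the continuous compact map
$$
(H,k,\rho,\varpi,\theta)\longmapsto\Big(H^+,\ k^+,\ \tfrac12\Re k^+,\ \tfrac\pi2+\theta-\arg\Lambda(\gamma),\ \theta+\frac{\Im k^+}{4\beta}\Big).
$$
Its last three components are $2\beta\cos^2\theta+o(1)$, $\frac\pi2+\theta+o(1)$ and $\theta-\frac12\sin2\theta+o(1)$. Since $0<2\beta<1$, it maps $\mathcal C$ into itself if $R$ is large, and then $d$ is large. By Schauder's theorem it has a fixed point.

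At a fixed point, $k$ is real and $\kappa=\ep k=2\Re\gamma$, so the three equations~\eqref{profile} hold. By~\eqref{kplus}, $\sin2\theta=o(1)$. Hence $\theta\to0$, $k\to4\beta$ and $\varpi\to\frac\pi2$. The convergence of $H$ follows from~\eqref{fixed} and Lemma~\ref{lemlinear}.
\end{proof}

From now on we fix one such solution for each large $d$.

\section{Blow-up from smooth data}\label{sec4}

We regard $X_\rad$ as a real Hilbert space. For $\Phi=Q+\zeta$, equation~\eqref{ss} becomes
$$
\partial_\sigma\zeta=\cL\zeta+\mathcal P(\zeta),\qquad \cL\zeta=\mathcal A\zeta-i(1+\kappa)\big[2\cT(\zeta,Q,Q)+\cT(Q,\zeta,Q)\big],
$$
where $\mathcal P$ is a bounded polynomial with only quadratic and cubic terms. By Proposition~\ref{prop1}(ii), $\cL-\mathcal A$ is compact. By~\eqref{norms}, $\|S(\sigma)\|=e^{-(1+\kappa)\sigma/2}$. So the semigroup $e^{\sigma\cL}$ has negative essential growth bound.

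The spectral theory of such semigroups~\cite[Sections IV.2 and V.3]{EN} gives an invariant splitting $X_\rad=X_u\oplus X_s$, with projections $P_u$ and $P_s$. The space $X_u$ is finite-dimensional, and its complexification is the sum of the generalized eigenspaces with $\Re\lambda\ge0$. For some $\delta>0$ and all $\sigma\ge0$,
$$
\|e^{\sigma\cL}P_s\|\lesssim e^{-2\delta\sigma},\qquad\|e^{-\sigma\cL}P_u\|\lesssim e^{\delta\sigma}.
$$

\begin{lemma}\label{lembrouwer}
There are $c,\rho_0>0$ with the following property. Let $0<\rho\le\rho_0$, and let $\iota$ be a continuous map from the closed ball of radius $\rho$ in $X_u$ to $X_\rad$, such that $\|\iota(a)-Q-a\|_X\le c\rho$. Then for some $a$, the solution of~\eqref{ss} with datum $\iota(a)$ converges exponentially to $Q$. In particular $\iota(a)\in\cB$.
\end{lemma}

\begin{proof}
For small $\zeta_0\in X_s$, the contraction principle in the norm $\sup_\sigma e^{\delta\sigma}\|\zeta(\sigma)\|_X$ solves
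$$
\zeta(\sigma)=e^{\sigma\cL}\zeta_0+\int_0^\sigma e^{(\sigma-\sigma')\cL}P_s\mathcal P(\zeta(\sigma'))\,d\sigma'-\int_\sigma^\infty e^{(\sigma-\sigma')\cL}P_u\mathcal P(\zeta(\sigma'))\,d\sigma' .
$$
The map $\chi(\zeta_0)=P_u\zeta(0)$ is Lipschitz, and is $O(\|\zeta_0\|^2)$. Set $\Gamma(Q+\zeta)=P_u\zeta-\chi(P_s\zeta)$. The solution issued from a zero of $\Gamma$ converges exponentially to $Q$.

Now $a-\Gamma(\iota(a))=O(c\rho+\rho^2)$. If $c$ and $\rho_0$ are small, this map sends the ball into itself, and Brouwer's theorem gives a zero of $\Gamma\circ\iota$. The last assertion follows from~\eqref{norms}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $(e_j)$ be a basis of $X_u$. Choose radial functions $Q^\circ,e_j^\circ\in C_c^\infty$ close to $Q,e_j$ in $X$. Lemma~\ref{lembrouwer} applies to $\iota(\sum a_je_j)=Q^\circ+\sum a_je_j^\circ$, and gives an element of $\cB\cap C_c^\infty$. The solution stays in the Schwartz class by Section~\ref{sec21}.

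For any datum in $\cB$, we may assume after a symmetry that $\Phi(\sigma)\to Q$ in $X$. Restricting to an annulus on which $Q\neq0$, we get $\|\Phi(\sigma)\|_{\dot L^{2,s}}\gtrsim1$ for large $\sigma$. The lower bound then follows from~\eqref{norms}.
\end{proof}

\section{Spectral stability}\label{sec5}

\subsection{The linearized operator}

We complexify $X_\rad$ as the space of pairs $\bff=(f,\tilde f)\in L^2(z^\kappa dz)^2$, the real elements being the pairs $(f,\bar f)$. By~\eqref{ssrad}, $\cL\bff=z\bff'+z\cK\bff$, where the first component of $\cK\bff$ is
$$
v z^\kappa\,\EE_\gamma\big[2f(zr_1)\overline{F(zr_2)}F(zr_3)+F(zr_1)\tilde f(zr_2)F(zr_3)\big].
$$
Here and below, the second component is obtained by exchanging the two entries of the pair and conjugating $v$, $F$ and $\gamma$. The spectral parameter $\lambda$ is never conjugated.

Let $F_\sharp=zF'+\frac{1+\kappa}2F$. We have the following eigenvectors:
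$$
\begin{array}{c|cccc}
\text{eigenvector}&(F,-\bar F)&(F_\sharp,\bar F_\sharp)&(zF,-z\bar F)&(zF',z\bar F')\\ \hline
\text{eigenvalue}&0&0&1&1+\kappa
\end{array}
$$
To check this, use~\eqref{profile} and $r_1+r_3-r_2=1$ for the first and the third. For the fourth, apply $z\partial_z$ to $zF'+vz^{1+\kappa}\cN(F,F,F)=0$. The second then follows from $\cL(F,\bar F)=-2(zF',z\bar F')$.

Let $E_0$ be the span of the first two, $E_1$ the span of the last two, and $E=E_0\oplus E_1$. Then $E$ is the complexification of the real span of $Q$, $iQ$, $i|\xi|^2Q$ and $\xi\cdot\nabla Q$, which is the tangent space to the orbit $\cG Q$.

\begin{proposition}\label{prop4}
For $d$ large, the complexification of $X_u$ is $E$.
\end{proposition}

The proof occupies the rest of this section. We take $\alpha=\frac12$ and drop it from the notation. For $\Re\lambda\ge0$, the resolvent of $z\partial_z$ is given by
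$$
(\lambda-z\partial_z)^{-1}(z\phi)=J_\lambda\phi,\qquad J_\lambda\phi(z)=\int_z^\infty(z/y)^\lambda\phi(y)\,dy .
$$
If $\|\phi\|_Y\le1$, then $|J_\lambda\phi|\le\int_z^\infty|\phi|\lesssim w$. Moreover, for $0<\delta\le\frac14$,
\begin{equation}\label{Jzero}
\begin{aligned}
&|J_\lambda\phi|\lesssim z^\delta&&\text{if }\Re\lambda\ge\delta,\\
&J_\lambda\phi=cz^\lambda+O(\sqrt z),\quad c=\int_0^\infty y^{-\lambda}\phi\,dy,&&\text{if }0\le\Re\lambda\le\tfrac14 .
\end{aligned}
\end{equation}

\begin{lemma}\label{lemreg}
If $\Re\lambda\ge0$ and $(\lambda-\cL)\bff=\bfe\in E$, then $|\bff|\lesssim(1+z^{-1/16})w$, and $\cK\bff$ is continuous and tight. The constants may depend on $d$ and $\bff$.
\end{lemma}

\begin{proof}
Let $V$ be the Banach space of continuous pairs satisfying this bound. It is densely embedded in $\mathcal H=L^2(z^\kappa dz)^2$. By~\eqref{product} and Proposition~\ref{prop2}(ii), $\cK$ maps bounded sets of $V$ to tight families. Then $J_\lambda$ maps these to locally equicontinuous families which are $O(w(1+z)^{-1/32})$. So $J_\lambda\cK$ is compact on $V$. It is also compact on $\mathcal H$.

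Thus $I-J_\lambda\cK$ has index zero on both spaces. Its kernel on $V$ is contained in its kernel on $\mathcal H$. The kernel of its adjoint on $\mathcal H^*$ injects into the kernel of its adjoint on $V^*$. The four kernels therefore have the same dimension, and both inclusions are equalities. It follows that every solution in $\mathcal H$ of $(I-J_\lambda\cK)\bff\in V$ lies in $V$. This applies here, because $(I-J_\lambda\cK)\bff=J_\lambda(\bfe/z)\in V$.
\end{proof}

Suppose that Proposition~\ref{prop4} fails along a sequence $d\to\infty$. For each such $d$, an eigenvector of $\cL$ in the quotient by $E$ provides $\lambda$ and $\bff$ with
\begin{equation}\label{contra}
\Re\lambda\ge0,\qquad\bff\notin E,\qquad(\lambda-\cL)\bff=\bfe\in E .
\end{equation}
Since $\cL$ is diagonalizable on $E$, we may modify $\bff$ so that $(\lambda-\cL)\bfe=0$. We pass to subsequences freely, and assume that $\lambda\to\lambda_\infty\in\CC\cup\{\infty\}$.

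\subsection{Eigenvalues away from zero}

We first rule out $\lambda_\infty\neq0$. In this case $\bfe=0$ for large $d$, unless $\lambda_\infty=1$. If $\lambda_\infty=1$, then $\bfe\in E_1$. The space $z^{-1}E_1$ converges in $Y^2$ to $e^{-z}\CC^2$. So in that case we may subtract an element of $E_1$ from $\bff$ to obtain $\int_0^\infty\bff\,dz=0$, and we still have $\bfe\in E_1$.

By Lemma~\ref{lemreg}, $\bff=J_\lambda\phi$ with $\phi=\cK\bff+\bfe/z\in Y^2$. We normalize by
\begin{equation}\label{normal}
\|\phi\|_{Y^2}+\|\bfe/z\|_{Y^2}=1 .
\end{equation}
Then $|\bff|\lesssim w$ uniformly in $d$. By Lemma~\ref{lemlimit}, the first component of $\cK\bff$ is
\begin{equation}\label{Klimit}
2z^{-1}e^{-z}*f+e^{-z}\,\EE_\infty\tilde f(\ep z\eta)+o(1)\qquad\text{in }Y .
\end{equation}
The two main terms are tight. They are locally equicontinuous, because $\bff$ is bounded and $u$, $\eta$ have densities. So we may assume that $\phi\to\phi_\infty$ and $\bfe/z\to\bfe_\infty/z$ in $Y^2$, with $\bfe_\infty\in ze^{-z}\CC^2$.

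If $\lambda_\infty=\infty$, then $\sup|J_\lambda\phi|\to0$. This follows by an integration by parts when $\phi\in C_c^\infty(0,\infty)$, and in general from $\sup|J_\lambda\phi|\le\|\phi\|_{L^1}$. Then~\eqref{Klimit} gives $\phi_\infty=0$, contradicting~\eqref{normal}.

Now let $\lambda_\infty$ be finite. Then $\bff\to J_{\lambda_\infty}\phi_\infty$ pointwise, dominated by $w$. We drop the subscript $\infty$ from the limits. By~\eqref{Jzero} and~\eqref{Klimit},
\begin{equation}\label{limiteig}
\lambda f-zf'-2e^{-z}*f=B\tilde c\,z^{1+\lambda}e^{-z}+e,
\end{equation}
where $e$ is the first component of $\bfe$, and there is a symmetric equation for $\tilde f$. If $\Re\lambda>0$, the term containing $B$ is absent. If $\Re\lambda=0$, then $c,\tilde c$ are the coefficients of $z^\lambda$ in $f,\tilde f$ at the origin, and $B=\mu\,\EE_\infty\eta^\lambda$. Here $\mu$ is the limit of $\ep^\lambda$ along the original sequence, so $|\mu|\le1$. Since $\lambda\ne0$ and $\eta$ has a density, $|B|<1$.

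Let $\widehat f(p)=\int_0^\infty e^{-pz}f\,dz$ and $G=(p+1)^2\widehat f$. The function $G$ is holomorphic for $\Re p>-\frac12$, and
\begin{equation}\label{laplace}
(p+1)^2\big(\lambda f-zf'-2e^{-z}*f\big)^{\wedge}=pG'+(\lambda-1)G .
\end{equation}
For $\lambda\notin\{0,1\}$ with $\Re\lambda\ge0$, the function $p^{1-\lambda}$ is not holomorphic at $0$. So the homogeneous equation has no nonzero solution. There are three cases.
\begin{itemize}
\item If $\Re\lambda>0$ and $\lambda\ne1$, then $\bff=0$.
\item If $\Re\lambda=0$, then $f=\frac{\lambda+1}{\lambda-1}B\tilde c\,z^\lambda e^{-z}$, since this function solves~\eqref{limiteig}. Hence $|c|=|B||\tilde c|$, and likewise $|\tilde c|=|B||c|$. So $c=\tilde c=0$ and $\bff=0$.
\item If $\lambda=1$, then $pG'$ equals the constant $(p+1)^2\widehat e$. Taking $p=0$ shows that $e=0$ and that $G$ is constant. As $G(0)=\int f=0$, we get $f=0$, and likewise for the second component.
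\end{itemize}
In all cases $\bff=\bfe=0$, hence $\phi=0$, which contradicts~\eqref{normal}.

\subsection{Eigenvalues near zero}

It remains to treat $\lambda_\infty=0$. Choose $\nu_d\to0$, larger than $\ep^{1/4}$ and than the modulus of the eigenvalue in~\eqref{contra}. We now let $\lambda$ vary in
$$
D=\{|\lambda|\le\nu_d,\ \Re\lambda\ge-1/\sL\}.
$$
All the estimates below are uniform on $D$. Note that $|r_2^\lambda|\lesssim|\eta^\lambda|$ there.

\underline{Step 1: reduction to a matrix.}
Define $\cR_\lambda:Z^2\to Y^2$ by
$$
\cR_\lambda\bfh=\bfh'+z^{-\lambda}\cK(z^\lambda\bfh)=-z^{-1-\lambda}(\lambda-\cL)(z^\lambda\bfh).
$$
The conjugation by $z^\lambda$ inserts the factors $r_1^\lambda$ and $r_2^\lambda$ in the two terms of $\cK$. By~\eqref{product} and Proposition~\ref{prop2}(ii), $\cR_\lambda$ is bounded and holomorphic in $\lambda$.

On $(Z^0)^2$ we have $\cR_\lambda=\cD_1\oplus\cD_1+o(1)$ in norm. Indeed, in the first term of $\cK$, replacing $r_1^\lambda$ by $1$ costs $O(|\lambda|)$, and Lemma~\ref{lemlimit} then applies. The second term is tight, and it tends to zero because $|\tilde h(zr_2)|\lesssim\sqrt{\ep z\eta}$.

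By Lemma~\ref{lemlinear}, each $\phi\in Y^2$ is therefore uniquely of the form $\cR_\lambda\bfh+\bfk_\lambda(\phi)\,e^{-z}\log z$, with $\bfh\in(Z^0)^2$ and $\bfk_\lambda(\phi)\in\CC^2$. The map $\bfk_\lambda$ is holomorphic in $\lambda$, and $\bfk_\lambda=\ell_1\oplus\ell_1+o(1)$. For $\bfc=(c,\tilde c)\in\CC^2$, put
$$
M(\lambda)\bfc=\bfk_\lambda\cR_\lambda(cF,\tilde c\bar F).
$$
Then $\bfk_\lambda\cR_\lambda\bfh=M(\lambda)\bfh(0)$ for all $\bfh\in Z^2$, and $\cR_\lambda$ is injective on $(Z^0)^2$.

Let $\bff$ be an eigenvector with eigenvalue $\lambda\in D$, $\Re\lambda\ge0$, and let $\bfh=z^{-\lambda}\bff$. By Lemma~\ref{lemreg}, $\bfh'=-z^{-\lambda}\cK\bff\in Y^2$. So $\bfh\in Z^2$ and $\cR_\lambda\bfh=0$. Hence $\bfh(0)\ne0$ and $M(\lambda)\bfh(0)=0$. The values at $z=0$ of the elements of $E_0$ span $\CC^2$. It follows that $M(0)=0$ and $\ker\cL=E_0$.

Suppose next that $-\cL\bff=\bfe\in E_0\setminus\{0\}$, and let $\bfh=\bff+\bfe\log z$. By Lemma~\ref{lemreg}, $\bfh'=-\cK\bff-\log z\,\cK\bfe\in Y^2$. Thus $\bfh\in Z^2$, and
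$$
\cR_0\bfh=\cK(\bfe\log z)-\log z\,\cK\bfe=\partial_\lambda\cR_\lambda|_{\lambda=0}\,\bfe .
$$
So $\cR_\lambda(\bfe-\lambda\bfh)=O(\lambda^2)$ for fixed $d$. This gives $M'(0)\bfe(0)=0$, with $\bfe(0)\ne0$.

To contradict~\eqref{contra}, it is therefore enough to prove that
\begin{equation}\label{goal}
\text{the holomorphic matrix $M(\lambda)/\lambda$ is invertible for $\lambda\in D$ with $\Re\lambda\ge0$.}
\end{equation}

\underline{Step 2: two evaluations of $\bfk_\lambda$.}
Introduce the random function
$$
\Pi(z)=vz^\kappa F(zr_1)\overline{F(zr_2)}F(zr_3).
$$
By~\eqref{profile}, $\EE_\gamma\Pi=-F'$. Since $F=F_v+\ep H$ and $0<\kappa\lesssim\ep$,
$$
|\Pi-vF_v|\lesssim\ep\,(1+\eta)(1+|\log z|)(1+z)e^{-2z/3}.
$$
For a random variable $\Xi$, write $\|\Xi\|=(\EE^*|\Xi|^2)^{1/2}$. We deduce that
\begin{equation}\label{factor}
\EE_\gamma[\Pi\,\Xi]=-F'\,\EE_\gamma\Xi+O(\ep\|\Xi\|)\qquad\text{in }Y,
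\end{equation}
and that this remains true after multiplication by $z$.

The pair $(czF,\tilde cz\bar F)$ belongs to $(Z^0)^2$, so $\bfk_\lambda$ annihilates its image under $\cR_\lambda$. By Proposition~\ref{prop2}(i), $\EE_\gamma[\Pi(2r_1-1)]=\EE_\gamma[\Pi r_2]$. The first component of this image is thus
$$
cF+z\,\EE_\gamma\Big[\Pi\,\big(2c\,r_1(r_1^\lambda-1)+(c+\tilde c)r_2+\tilde c\,r_2(r_2^\lambda-1)\big)\Big].
$$
We have $\|r_2\|\lesssim\ep$ and $\|r_2(r_2^\lambda-1)\|\lesssim\ep\sL|\lambda|$. Also $\|r_1(r_1^\lambda-1)\|\lesssim|\lambda|$, and $\EE_\gamma[2r_1(r_1^\lambda-1)]=\lambda(-\frac12+o(1))$ because $\int_0^12u\log u\,du=-\frac12$. By~\eqref{factor}, the expression above equals
$$
cF-\tfrac12c\lambda\,ze^{-z}+o(|\lambda||\bfc|)+O(\ep|c+\tilde c|).
$$
Since $\ell_1(ze^{-z})=2$, we obtain
\begin{equation}\label{kF}
\bfk_\lambda(cF,\tilde c\bar F)=\lambda\bfc+o(|\lambda||\bfc|)+O(\ep|c+\tilde c|).
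\end{equation}

Next, $-F'=vF-\ep(H'+vH)$, and $H'+vH\to H_\infty'+H_\infty$ in $Y$. Let $G=(p+1)^2\widehat H_\infty$. Multiply~\eqref{Hinf} by $-z$, and use~\eqref{laplace} with $\lambda=0$. This gives
$$
pG'-G=-4\beta\Big(\frac1{1+p}+\log(1+p)\Big)+\text{constant}.
$$
Differentiating twice at $p=0$ yields $G''(0)=-4\beta$. On the other hand,
$$
G''(0)=\int_0^\infty(z^2-4z+2)H_\infty\,dz=\ell_1(H_\infty'+H_\infty).
$$
Combining this with~\eqref{kF} and $v\to1$, we find
\begin{equation}\label{kFprime}
\bfk_\lambda(-cF',-\tilde c\bar F')=(\lambda+4\beta\ep)\,\bfc+o\big((|\lambda|+\ep)|\bfc|\big)+O(\ep|c+\tilde c|).
\end{equation}

\underline{Step 3: the range $|\lambda|\ge\ep^{1/4}$.}
The first component of $\cR_\lambda(cF,\tilde c\bar F)$ is
\begin{equation}\label{RF}
\EE_\gamma\Big[\Pi\,\big(c\,(2r_1^\lambda-1)+\tilde c\,r_2^\lambda\big)\Big].
\end{equation}
Let $a(\lambda)=\EE_\gamma[2r_1^\lambda-1]$ and $b(\lambda)=\EE_\gamma r_2^\lambda$, and write $a^*(\lambda)=\overline{a(\bar\lambda)}$, and likewise for $b$. By~\eqref{factor} and~\eqref{kFprime},
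\begin{equation}\label{MN}
M(\lambda)=\lambda\,(I+o(1))\,N(\lambda)+O(\ep),\qquad N=\begin{pmatrix}a&b\\ b^*&a^*\end{pmatrix}.
\end{equation}
The matrix $N$ is bounded on $D$. So if $M(\lambda)$ is singular, then $|\lambda|\,|\det N(\lambda)|\lesssim\ep$.

Since $r_2=\ep\eta$, we can write $\det N=aa^*\big(1-e^{-2\sL\lambda+\psi(\lambda)}\big)$, where $\psi$ is holomorphic on a fixed disc around $0$, real on the real axis, and $\psi(0)=0$. On this disc, uniformly,
$$
a(\lambda)\to\frac{1-\lambda}{1+\lambda},\qquad \psi(\lambda)\to2\log\EE_\infty\eta^\lambda-2\log\frac{1-\lambda}{1+\lambda}.
$$
The last logarithm is odd. Hence $\psi''(0)$ tends to twice the variance of $\log\eta$ under $\EE_\infty$, which is positive. For $\lambda=\rho+i\omega\in D$ with $\rho\ge0$, it follows that
$$
\Re\big(-2\sL\lambda+\psi(\lambda)\big)\le-(2\sL-C)\rho-c_0\,\omega^2\le-c_0|\lambda|^2,
$$
with $C,c_0>0$ independent of $d$. Thus $|\det N|\gtrsim|\lambda|^2$, and $M(\lambda)$ can be singular only if $|\lambda|^3\lesssim\ep$. This proves~\eqref{goal} for $|\lambda|\ge\ep^{1/4}$.

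\underline{Step 4: the range $|\lambda|\le\ep^{1/4}$.}
This disc is contained in $D$, and $|\lambda|\sL=o(1)$ on it. So all the entries of $N$ are $1+o(1)$. On the boundary circle, \eqref{MN} gives
\begin{equation}\label{col1}
\lambda^{-1}M(\lambda)(1,1)=(2,2)+o(1).
\end{equation}
By the maximum principle, \eqref{col1} holds in the whole disc.

For $\bfc=(1,-1)$, the random variable in~\eqref{RF} is
$$
2r_1^\lambda-1-e^{-\lambda\sL}\eta^\lambda=\lambda\sL\,(1+\Xi),\qquad\|\Xi\|\lesssim\sL^{-1}+|\lambda|\sL=o(1).
$$
We apply~\eqref{factor} to $\Xi$, and use the exact identity $\EE_\gamma\Pi=-F'$ for the leading term. This gives
$$
\cR_\lambda(F,-\bar F)=\lambda\sL\big[(-c_1F',-\tilde c_1\bar F')+o(\ep)\big],
$$
with constants $c_1=1+o(1)$ and $\tilde c_1=-1+o(1)$. Since $c_1+\tilde c_1=o(1)$, \eqref{kFprime} yields
\begin{equation}\label{col2}
\lambda^{-1}M(\lambda)(1,-1)=\sL\big[(\lambda+4\beta\ep)(1,-1)+o(|\lambda|+\ep)\big].
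\end{equation}
If $\Re\lambda\ge0$, then $|\lambda+4\beta\ep|\gtrsim|\lambda|+\ep$. The vectors~\eqref{col1} and~\eqref{col2} are therefore independent, including at $\lambda=0$ by continuity. This proves~\eqref{goal}, and with it Proposition~\ref{prop4}.\qed

\section{Stable and generic blow-up}\label{sec6}

\begin{proof}[Proof of Theorem~\ref{thm3}]
The set $\cB$ is invariant under $\cG$. It is also invariant under the flow of~\eqref{CR}, forwards and backwards, because $g_*(t)\in\cG Q$ for all $t<1$.

\underline{Step 1: $\cB$ is open.}
Both $|\xi|^2Q$ and $\xi\cdot\nabla Q$ belong to $X$. By Proposition~\ref{prop4}, we can thus parametrize a neighborhood of the identity in $\cG$ as $a\mapsto G_a$, with $a\in X_u$ and
$$
G_aQ=Q+a+o(\|a\|)\qquad\text{as }a\to0 .
$$
Fix $\rho$ small. If $g_0\in X_\rad$ is close enough to $Q$, then Lemma~\ref{lembrouwer} applies to $\iota(a)=G_ag_0$, and so $g_0\in\cB$. Thus $\cB$ contains an open ball $B_r(Q)$ of $X_\rad$.

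For any $g_0\in\cB$, the solution enters the open set $\cG B_r(Q)\subset\cB$ before it blows up. By continuity of the flow, so do the solutions with nearby data. This proves (i).

\underline{Step 2: perturbation of a global solution.}
Let $g_0$ be as in (ii), and let $\delta>0$. The solution $b(t)$ with datum $g_0/\delta$ exists for all $t\ge0$. Let $f(t)$ be the solution constructed in the proof of Theorem~\ref{thm2}, so that $f(0)\in C_c^\infty$ and $S(\sigma)f(t)\to Q$ as $t\to1$. Since $b$ is bounded in $X$ on $[0,1]$, we can fix $t_1<1$, with corresponding $\sigma_1$, such that
\begin{equation}\label{t1}
\|S(\sigma_1)f(t_1)-Q\|_X+(1-t_1)^{1/2}\|b(t_1)\|_X<r .
\end{equation}
Let $U_n$ be the multiplication by $e^{in|\xi|^2}$. It is an isometry of $X$ and of $L^{2,s}$, and it commutes with the flow. By the Riemann--Lebesgue lemma, $U_n^{\pm1}\to0$ weakly on $X$.

Insert $f(t)+U_nb(t)$ into~\eqref{CR}. The error is a sum of mixed terms. Those with one factor $U_nb$ tend to zero in $X$ for each $t$, by Proposition~\ref{prop1}(ii). So do those with two such factors, after we apply $U_n^{-1}$ and use~\eqref{sym}. By dominated convergence, the error tends to zero in $L^1([0,t_1];X)$.

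By Gronwall's lemma, the solution $g_n$ with datum $f(0)+U_ng_0/\delta$ exists on $[0,t_1]$ for large $n$, and
$$
\|g_n(t_1)-f(t_1)-U_nb(t_1)\|_X\to0 .
$$
By~\eqref{t1} and~\eqref{norms}, $S(\sigma_1)g_n(t_1)\in B_r(Q)$ for large $n$. Hence $g_n(0)\in\cB$. Applying $\delta U_n^{-1}\in\cG$, we conclude that
$$
g_0+\delta\,U_n^{-1}f(0)\in\cB .
$$
This datum is at distance $\delta\|f(0)\|_{L^{2,s}}$ from $g_0$, which proves (ii).

\underline{Step 3: conclusion.}
Let $O$ be a nonempty open subset of $L^{2,s}_\rad$. If $O$ contains a datum which is global forwards in time, then it meets $\cB$, by (ii). By (i), $\cB\cap O$ is then a nonempty open set of data which blow up. Otherwise, all the data in $O$ blow up. So the set of data which blow up in finite positive time has dense interior. The same holds for negative times, by the symmetry $g(t)\mapsto\overline{g(-t)}$. The intersection of these two interiors is open and dense.
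\end{proof}

\begin{thebibliography}{99}

\bibitem{BG} Biasi, Anxo; G\'erard, Patrick; Energy cascades and condensation via coherent dynamics in Hamiltonian systems, preprint (2024).

\bibitem{BMR} Bizo\'n, Piotr; Maliborski, Maciej; Rostworowski, Andrzej; Resonant dynamics and the instability of anti-de Sitter spacetime, arXiv:1506.03519.

\bibitem{BCGS} Buck, Kevin; Carballeira, Alvaro; G\'omez-Serrano, Javier; Shi, Jia; Blow-up for energy supercritical defocusing nonlinear Schr\"odinger equations in dimensions three, four and five, arXiv:2609.23685.

\bibitem{BGHS} Buckmaster, Tristan; Germain, Pierre; Hani, Zaher; Shatah, Jalal; Analysis of the (CR) equation in higher dimensions, arXiv:1610.05736.

\bibitem{BGHS1} Buckmaster, Tristan; Germain, Pierre; Hani, Zaher; Shatah, Jalal; Effective dynamics of the nonlinear Schr\"odinger equation on large domains, arXiv:1610.03824.

\bibitem{Chen} Chen, Xi; Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus, arXiv:2611.24906.

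\bibitem{CKSTT} Colliander, James; Keel, Markus; Staffilani, Gigliola; Takaoka, Hideo; Tao, Terence; Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation. \textit{Invent. Math.} 181 (2010), 39--113.

\bibitem{DS} Donninger, Roland; Sch\"orkhuber, Birgit; On blowup in supercritical wave equations. \textit{Comm. Math. Phys.} 346 (2016), 907--943.

\bibitem{EN} Engel, Klaus-Jochen; Nagel, Rainer; \textit{One-parameter semigroups for linear evolution equations.} Graduate Texts in Mathematics 194, Springer, 2000.

\bibitem{FGH} Faou, Erwan; Germain, Pierre; Hani, Zaher; The weakly nonlinear large-box limit of the 2D cubic nonlinear Schr\"odinger equation. \textit{J. Amer. Math. Soc.} 29 (2016), 915--982.

\bibitem{Hani} Hani, Zaher; Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations, arXiv:1210.7509.

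\bibitem{HPTV} Hani, Zaher; Pausader, Benoit; Tzvetkov, Nikolay; Visciglia, Nicola; Modified scattering for the cubic Schr\"odinger equation on product spaces and applications, arXiv:1311.2275.

\bibitem{MRRS} Merle, Frank; Rapha\"el, Pierre; Rodnianski, Igor; Szeftel, J\'er\'emie; On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations. \textit{Invent. Math.} 227 (2022), 247--413.

\end{thebibliography}
\end{document}
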